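\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\le{\leqslant}\def\ge{\geqslant}
\def\CC{\mathbb C}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}
\def\PP{\mathbb P}\def\EE{\mathbb E}
\def\bz{\mathbf z}\def\bx{\mathbf x}
\def\cP{\mathcal P}\def\cR{\mathcal R}\def\cE{\mathcal E}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Paucity with a bounded exponent]{Paucity with a bounded exponent in the\\
Br\"udern--Robert Diophantine system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the system
\[
z_1^{2j-1}+\ldots+z_{2k+2}^{2j-1}=0\quad(1\le j\le k)
\]
has $O(P^{\lambda_k})$ non-trivial integral solutions with $|z_i|\le P$, where
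$\lambda_k\to2$ as $k\to\infty$. In particular, the exponent is bounded
independently of $k$. This improves on the exponent $\sqrt{8k+9}-1+\varepsilon$
obtained by Wooley.
\end{abstract}
\maketitle

\section{Introduction}
Let $k\ge2$, and write $V_k(P)$ for the number of integral solutions of the equations
\begin{equation}\label{1.1}
\sum_{i=1}^{2k+2}z_i^{2j-1}=0\quad(1\le j\le k)
\end{equation}
with $|z_i|\le P$. A solution is \emph{trivial} if its coordinates can be split
into $k+1$ pairs, each with sum zero. The number $L_k(P)$ of trivial solutions in
this box has order $P^{k+1}$. We prove that the remaining solutions are bounded in
number by a power of $P$ that does not grow with $k$.

\begin{theorem}\label{t1.1}
There is an absolute constant $C$ such that, with $\lambda_k=2+Ck^{-1/1000}$, one has
\[
V_k(P)-L_k(P)\ll P^{\lambda_k}
\]
for every $k\ge2$.
\end{theorem}

Br\"udern and Robert \cite{BR} established an estimate of this shape with exponent
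$\frac67k+O(1)$, and Wooley \cite[Theorem 1.1]{Woo} reduced the exponent to
$\sqrt{8k+9}-1+\varepsilon$. For $k=2$, Vaughan and Wooley \cite{VW95} found the
true order of magnitude to be $P^2(\log P)^5$. Theorem \ref{t1.1} is of interest
for large $k$, and we have not tried to optimise the rate at which $\lambda_k$
tends to $2$. If there is any non-trivial solution, then its multiples show that
$V_k(P)-L_k(P)\gg P$. The best exponent that one could then hope for is $1$. We do
not attain it, for reasons given in \S7.

Next, let $V_{k,d}^*(P)$ count the integral solutions of
\[
\sum_{i=1}^{k+1}x_i^{(2j-1)d}=\sum_{i=1}^{k+1}y_i^{(2j-1)d}\quad(1\le j\le k)
\]
with $1\le x_i,y_i\le P$, and let $L_k^*(P)$ count those in which $\mathbf y$ is a
permutation of $\bx$.

\begin{theorem}\label{t1.2}
When $k\ge2$ and $d\ge1$, one has $V_{k,d}^*(P)-L_k^*(P)\ll P^{d\lambda_k}$.
\end{theorem}

For large $k$, the case $d=1$ sharpens \cite[Theorem 1.2]{Woo}. We also obtain
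$V_{k,d}^*(P)\sim(k+1)!P^{k+1}$ for $d\le(\frac12-o(1))k$, in place of the range
$d\le(3-2\sqrt2)(k-1)$ of \cite[\S5]{Woo}.

Our starting point is the multiplicative structure found in \cite{BR}, which is
exploited in \cite{Woo} by extracting common factors in the manner of Vaughan and
Wooley \cite{VW97}. We regard these common factors as defining lattices. In \S\S2
and 3 we show that fixing a divisor of size about $P^2$ confines a solution to a
variety of dimension $o(k)$. In \S4 we prove that subvarieties containing
non-trivial solutions have very large degree, apart from certain curves and
surfaces that are treated in \S5. The determinant method then shows, in \S6, that
each variety from \S3 contains only $P^{o(1)}$ non-trivial points away from these
curves and surfaces.

Throughout, we put $K=k+1$ and $n=2k+2$, and $P$ is large in terms of $k$. Implicit
constants may depend on $k$ and on the arbitrary positive number $\varepsilon$,
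whereas $C_1,C_2,\ldots$ are absolute constants. Varieties are complex and
projective unless stated otherwise. We write $X\subset\PP^{n-1}$ for the variety
defined by \eqref{1.1}, and $Y(P)$ for the set of rational points of height at most
$P$ on a variety $Y$.

\section{Multiplicative identities and lattices}
Write $u_{ij}=z_i+z_j$ for $i\ne j$, and let $c=c(\bz)$ be the elementary symmetric
polynomial of degree $n-1$. A \emph{matching} is a partition of $\{1,\ldots,n\}$
into pairs. The identity \eqref{2.2} below is a form of the relations in
\cite[Lemma 3]{BR} and \cite[Lemma 2.1]{Woo}.

\begin{lemma}\label{l2.1}
Let $\bz\in\CC^n$ satisfy \eqref{1.1}. Then, for a monic polynomial $g$ of degree $K$,
\begin{gather}
\prod_{i=1}^n(T-z_i)=g(T^2)-cT,\label{2.1}\\
\prod_{j\ne i}u_{ij}=c\quad(1\le i\le n),\label{2.2}\\
\sum_{i=1}^n\frac{z_i}{U-z_i^2}=c\,\frac{2Ug'(U)-g(U)}{g(U)^2-c^2U}.\label{2.3}
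\end{gather}
The solution is trivial if and only if $c=0$. If $\bz$ is integral and $p$ is an
odd prime dividing $c$, then there is a matching $M_p$ with $p\mid u_{ij}$ for all
$\{i,j\}\in M_p$.
\end{lemma}

\begin{proof}
By Newton's formulae, the elementary symmetric polynomials of degrees
$1,3,\ldots,2k-1$ vanish. This gives \eqref{2.1}. If $f(T)$ denotes that
polynomial, then $f(-T)-f(T)=2cT$. Putting $T=z_i$ gives \eqref{2.2} when
$z_i\ne0$, and when $z_i=0$ it follows from the definition of $c$. Logarithmic
differentiation of $f(T)/f(-T)$ gives \eqref{2.3}. Finally, if $c$ vanishes in
$\CC$ or in $\mathbb F_p$, then $f$ is even over that field, so its roots fall into
pairs with sum zero. Conversely, trivial solutions have $c=0$ by \eqref{2.2}.
\end{proof}

Until the end of \S3 we suppose that $k$ exceeds a large absolute constant, and we put
\[
\delta=\lfloor n^{1/31}\rfloor^{-1}\quad\text{and}\quad Q=nP.
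\]
The \emph{weight} of a non-zero integer $q$ is $w(q)=\log|q|/\log Q$, and the weight
of a set of primes is that of their product. For each non-trivial solution $\bz$
counted by $V_k(P)$ we fix a choice of the matchings $M_p$. Since $0<|u_{ij}|\le Q$,
every prime factor of $c$ has weight at most $1$, and
\begin{equation}\label{2.4}
\sum_{p:\,\{i,j\}\in M_p}w(p)\le1\quad(i\ne j).
\end{equation}

Let $R$ be a random subset of $\{1,\ldots,n\}$ containing each index independently
with probability $\delta$. If numbers $a_j\in[0,1]$ have sum $\sigma\ge4\delta^{-2}$,
then Chebyshev's inequality gives
\begin{equation}\label{2.5}
\Pr\Bigl(\sum_{j\in R}a_j<\tfrac12\delta\sigma\Bigr)\le\frac4{\delta\sigma}\le\delta.
\end{equation}
Note that $\frac12\delta\sigma\ge2$ here. For a lattice $\Lambda\subseteq\ZZ^n$, let
$W(\Lambda)$ be the real span of $\Lambda\cap[-P,P]^n$.

\begin{lemma}\label{l2.2}
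Let $q_{ij}=q_{ji}$ be natural numbers, and let $\Lambda$ be the lattice defined by
$q_{ij}\mid x_i+x_j$ $(i\ne j)$. Put $q_i=\lcm\{q_{ij}:j\in R,\ j\ne i\}$, and suppose
that $\Pr(w(q_i)<7/6)\le\delta$ for each $i$. Then $\dim W(\Lambda)\le14\delta n$.
\end{lemma}

\begin{proof}
Let $E=\{i:w(q_i)<7/6\}$, and fix $R$ with $|R|+|E|\le2\delta n$. Put
$m=\dim W(\Lambda)$, and form a matrix whose rows are $m$ independent vectors of
$\Lambda\cap[-P,P]^n$. Extend a maximal independent set of the columns indexed by
$R$ to a set of $m$ independent columns. Their determinant is non-zero and has
absolute value at most $Q^m$.

By the Chinese remainder theorem, the $i$th column is congruent modulo $q_i$ to an
integral combination of the columns indexed by $R$. When $i\notin R$, subtracting
this combination does not alter the determinant. Hence the determinant is divisible
by the product of the $q_i$ over the chosen columns outside $R\cup E$. Thus
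$\frac76(m-2\delta n)\le m$, and the lemma follows.
\end{proof}

For a subspace $W\subseteq\mathbb R^n$ and a matching $M$, let $r(W,M)$ be the rank
on $W$ of the forms $x_i+x_j$ with $\{i,j\}\in M$.

\begin{lemma}\label{l2.3}
Let $\cP$ be a set of odd prime factors of $c$ having weight $\sigma$, and let
$\dim W=m$. Then
\[
\sum_{p\in\cP}w(p)r(W,M_p)\ge\tfrac12\sigma m-\tfrac12\sqrt{\sigma mn}.
\]
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $W$, and let $S_p$ be the permutation
matrix exchanging the members of each pair in $M_p$. The matrix
$\frac12\Pi(I+S_p)\Pi$ has rank $r(W,M_p)$ and eigenvalues in $[0,1]$. Hence
$r(W,M_p)\ge\frac12m+\frac12\tr(\Pi S_p)$. By \eqref{2.4}, the entries of
$S=\sum w(p)S_p$ lie in $[0,1]$, and their sum is $\sigma n$. Cauchy's inequality
therefore gives $|\tr(\Pi S)|\le\sqrt{\sigma mn}$.
\end{proof}

\section{Confinement to varieties of small dimension}
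In this section we prove the following covering theorem.

\begin{theorem}\label{t3.1}
The non-trivial solutions counted by $V_k(P)$ lie on $O(P^{2+33\delta})$
subvarieties of $\PP^{n-1}$, each of degree $O(1)$ and dimension at most $14\delta n$.
\end{theorem}

Call a prime \emph{small} if its weight is at most $\delta^4$, and \emph{large}
otherwise. A non-trivial solution is of the \emph{first type} if the small odd prime
factors of $c$ have total weight at least $\delta^{-4}$. It is of the \emph{second
type} if $c$ has at least $\delta^{-9}$ distinct large prime factors. All other
non-trivial solutions are of the \emph{third type}. It suffices to treat each type
separately.

We use the divisor bound freely, together with its standard companion: if
$1\le N\le P^{O(1)}$, then only $O(P^\varepsilon)$ integers of size $P^{O(1)}$ are
composed of primes dividing $N$.

\begin{lemma}\label{l3.2}
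The conclusion of Theorem \ref{t3.1} holds for solutions of the first type.
\end{lemma}

\begin{proof}
A \emph{labelled set} is a finite set $A$ of primes with a matching $M_p$ attached
to each $p\in A$. It determines the lattice
\[
\Lambda_A=\{\bx\in\ZZ^n:\ p\mid x_i+x_j\text{ whenever }p\in A,\ \{i,j\}\in M_p\}.
\]
Put $W_A=W(\Lambda_A)$ and $m(A)=\dim W_A$. Choose a basis of $W_A$ in
$\Lambda_A\cap[-P,P]^n$. For every matching $M$, evaluate the forms $x_i+x_j$
$(\{i,j\}\in M)$ on this basis, and choose a non-zero minor of order $r(W_A,M)$.
Let $\Delta(A)$ be the product of these minors, so that $0<|\Delta(A)|\le P^{O(1)}$.

Now fix a solution $\bz$ of the first type. Let $\cP$ be the set of small odd prime
factors of $c$, labelled as in \S2, and put $\sigma=w(\cP)\ge\delta^{-4}$. We have
$\bz\in W_A$ for all $A\subseteq\cP$. Write $B(A)=\{p\in\cP:p\mid\Delta(A)\}$. We
claim that some $A\subseteq\cP$ with $w(A)\le2+32\delta$ satisfies
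\begin{equation}\label{3.1}
m(A)\le\delta n\quad\text{or}\quad w(B(A))\ge\delta\sigma.
\end{equation}

This claim implies the lemma. As $\bz$ varies, there are
$O(P^{2+32\delta+\varepsilon})$ possible labelled sets $A$, and for each there are
$O(P^\varepsilon)$ possible labelled sets $B(A)$. In the first case of \eqref{3.1}
we use the space $W_A$. In the second, let $q_{ij}$ be the product of the
$p\in B(A)$ with $\{i,j\}\in M_p$. For fixed $i$ these integers are pairwise coprime,
have weights at most $1$, and have total weight at least $\delta^{-3}$. By
\eqref{2.5} and Lemma \ref{l2.2}, the space $W_{B(A)}$ has dimension at most
$14\delta n$.

Suppose that the claim is false. For $p\in\cP$, let $r_p(A)$ be the dimension of the
image of $W_A\cap\ZZ^n$ in $\mathbb F_p^K$ under the forms $x_i+x_j$
$(\{i,j\}\in M_p)$. The index of $W_A\cap\Lambda_A$ in $W_A\cap\ZZ^n$ is
$\prod_{p\in A}p^{r_p(A)}$. By Hadamard's inequality it is at most $Q^{m(A)}$, and so
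\begin{equation}\label{3.2}
\sum_{p\in A}w(p)r_p(A)\le m(A).
\end{equation}
Since $W_{A\cup\{p\}}\cap\ZZ^n$ is a direct summand of $W_A\cap\ZZ^n$, we also have
\begin{equation}\label{3.3}
r_p(A\cup\{p\})\ge r_p(A)-\bigl(m(A)-m(A\cup\{p\})\bigr).
\end{equation}
Moreover, $r_p(A)\ge r(W_A,M_p)$ when $p\notin B(A)$. Hence, if $w(A)\le2+32\delta$,
Lemma \ref{l2.3} and the failure of \eqref{3.1} give
\begin{equation}\label{3.4}
\sum_{p\in\cP}w(p)r_p(A)\ge(\tfrac12-2\delta)\sigma m(A).
\end{equation}

Let $A$ contain each element of $\cP$ independently with probability $t$, and put
$F(t)=\EE\,m(A)$. Differentiating as in the Margulis--Russo formula, we obtain
\[
-F'(t)=\sum_{p\in\cP}\EE\bigl(m(A\setminus\{p\})-m(A\cup\{p\})\bigr)
\ge\sum_{p\in\cP}\EE\bigl(m(A)-m(A\cup\{p\})\bigr).
\]
As $0\le F\le n$, the mean value theorem supplies $t$ with
\[
2+30\delta\le t\sigma\le2+31\delta\quad\text{and}\quad-F'(t)\le n\sigma/\delta.
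\]
The variance of $w(A)$ is at most $3\delta^4$, so $w(A)\le2+32\delta$ with
probability at least $1-3\delta^2$. In particular, $F(t)\ge\frac12\delta n$. On the
other hand, \eqref{3.2}, \eqref{3.3} and \eqref{3.4} show that
\begin{align*}
F(t)&\ge t\sum_{p\in\cP}w(p)\,\EE\,r_p(A\cup\{p\})\\
&\ge t\sigma(\tfrac12-2\delta)\bigl(F(t)-3\delta^2n\bigr)+\delta^4tF'(t)\\
&\ge(1+10\delta)\bigl(F(t)-3\delta^2n\bigr)-3\delta^3n.
\end{align*}
Hence $F(t)\le\frac25\delta n$. This contradiction proves the claim.
\end{proof}

\begin{lemma}\label{l3.3}
The solutions of the second type lie on $O(1)$ varieties, independent of $P$, each
of dimension less than $3\delta n$.
\end{lemma}

\begin{proof}
We first make an observation about a graded algebra $\mathcal C$ generated over
$\QQ$ by at most $n$ elements of degree one. It has a basis of monomials closed
under taking divisors. Count the pairs $(\mu,x_i\mu)$ of basis monomials of degrees
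$a-1$ and $a$, each weighted by the exponent of $x_i$ in $x_i\mu$. This gives
$a\dim\mathcal C_a\le(n+a)\dim\mathcal C_{a-1}$. Thus, if $\mathcal C=\mathcal C'[x]$
is a polynomial ring over $\mathcal C'$ and $a\le n$, then
\begin{equation}\label{3.5}
\dim\mathcal C'_a=\dim\mathcal C_a-\dim\mathcal C_{a-1}\le e^{-a/(2n)}\dim\mathcal C_a.
\end{equation}

Put $J=\delta^{-9}$ and $a=\delta^{-3}$. We may fix matchings $M_1,\ldots,M_J$ and
consider only the solutions for which these belong to distinct large primes
$p_1,\ldots,p_J$. By \eqref{2.4}, each pair occurs in at most $\delta^{-4}$ of the
$M_l$. Write $M_l(i)$ for the partner of $i$. Applying \eqref{2.5} with
$a_j=\delta^4\#\{l:M_l(i)=j\}$, we find sets $R$ and $E$ with $|R|+|E|\le2\delta n$
such that each $i\notin E$ has $M_l(i)\in R$ for at least $\frac12\delta J$ values
of $l$.

Let $Y\subseteq\PP^{n-1}$ be a fixed variety, defined and irreducible over $\QQ$,
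with $\dim Y\ge3\delta n$. Let $\mathcal A$ be the subring of its homogeneous
coordinate ring generated by the $z_j$ with $j\in R$. There is a set $S$, disjoint
from $R\cup E$ and with $|S|\ge\delta n$, such that the $z_i$ $(i\in S)$ are
algebraically independent over $\mathcal A$. Put
$\mathcal B=\mathcal A[z_i:i\in S]$ and $S_l=\{i\in S:M_l(i)\in R\}$. Since
$\sum_l|S_l|\ge\frac12\delta J|S|$, the set $I$ of indices $l$ with
$|S_l|\ge\frac14\delta^2n$ has at least $\frac14\delta J$ elements.

For $l\in I$, the substitution $z_i\mapsto-z_{M_l(i)}$ $(i\in S_l)$ maps $\mathcal B$
onto $\mathcal A[z_i:i\in S\setminus S_l]$. By \eqref{3.5}, its kernel in
$\mathcal B_a$ has codimension at most
$e^{-1/(8\delta)}\dim\mathcal B_a<J^{-1}\dim\mathcal B_a$. These kernels therefore
share a non-zero element. After clearing denominators, we obtain an integral form
$G$ of degree $a$ that does not vanish on $Y$, and that for each $l\in I$ agrees on
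$Y$ with an element of the ideal of $\ZZ[\bz]$ generated by the $u_{ij}$ with
$\{i,j\}\in M_l$.

If one of our solutions $\bz$ lies on $Y$, then $G(\bz)$ is divisible by
$\prod_{l\in I}p_l$, whose weight is at least $\frac14\delta^{-4}\ge a+1$. Since
$G(\bz)\ll P^a$, it follows that $G(\bz)=0$. We start from $Y=\PP^{n-1}$, and
repeatedly replace $Y$ by the components of $Y\cap\{G=0\}$. This process is
independent of $P$, and it terminates with the required varieties.
\end{proof}

\begin{lemma}\label{l3.4}
The conclusion of Theorem \ref{t3.1} holds for solutions of the third type.
\end{lemma}

\begin{proof}
For such a solution, the distinct prime factors of $c$ have total weight at most
$2\delta^{-9}$. Let $\mathcal G$ be the set of primes with $v_p(c)\ge\delta^{-5}$.

Suppose first that $w(\mathcal G)>2$. Take primes from $\mathcal G$ in decreasing
order until their weight reaches $4/3$. This gives $A\subseteq\mathcal G$ with
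$4/3\le w(A)\le2$. Let $q_{ij}$ be the largest divisor of $u_{ij}$ composed of primes
in $A$. There are $O(P^{2+\varepsilon})$ possible arrays $(q_{ij})$, so it suffices
to check the hypothesis of Lemma \ref{l2.2}.

Fix $i$, and let $A_1$ consist of the primes in $A$ dividing $u_{ij}$ for at least
$\delta^{-2}$ indices $j$. The expected weight of the primes in $A_1$ not dividing
$q_i$ is at most $2e^{-1/\delta}$. If $w(A_1)\ge5/4$, the hypothesis follows from
Markov's inequality. Otherwise $w(A\setminus A_1)\ge1/12$. By \eqref{2.2}, each
$p\in A\setminus A_1$ has $v_p(u_{ij})\ge\delta^{-3}$ for some $j=j(p)$. The numbers
\[
a_j=\sum_{p:\,j(p)=j}v_p(u_{ij})w(p)
\]
lie in $[0,1]$ and have sum at least $\delta^{-3}/12$. Since
$w(q_i)\ge\sum_{j\in R}a_j$, the hypothesis follows from \eqref{2.5}.

Suppose next that $w(\mathcal G)\le2$. We count these solutions directly. Write
$u_{ij}=q_{ij}b_{ij}$, where $q_{ij}$ is now the largest divisor composed of primes
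in $\mathcal G$. Again there are $O(P^{2+\varepsilon})$ possible arrays $(q_{ij})$.
By \eqref{2.2}, we have $\sum_{j\ne i}w(b_{ij})\le2\delta^{-14}$ for each $i$. By
averaging and relabelling, we may suppose that $w(b_{12}b_{13}b_{23})\le\delta$.

Let $R'$ contain each index independently with probability $\delta^{15}$. Let $b$ be
the product of the odd primes $p\mid c$ for which no pair of $M_p$ lies in $R'$. The
expected weight of $b\prod_{j\in R'\setminus\{1\}}b_{1j}$ is at most
\[
2\delta^{-9}(1-\delta^{30})^{n/2}+2\delta\le3\delta,
\]
because $n\ge\delta^{-31}$. Fix $R'$ for which this weight is at most $3\delta$.
There are $O(P^{4\delta+\varepsilon})$ choices for $R'$, $b$, $b_{12}$, $b_{13}$,
$b_{23}$ and the $b_{1j}$ with $j\in R'\setminus\{1\}$. Together with the $q_{ij}$,
these determine $z_1$, and then $z_j$ for $j\in R'$. Every prime factor of $c$ now
divides the known non-zero integer $2b\prod_{i,j\in R',\,i<j}u_{ij}$. This leaves
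$O(P^\varepsilon)$ choices for all the $u_{ij}$, and hence for $\bz$. We obtain
$O(P^{2+4\delta+\varepsilon})$ points in all.
\end{proof}

Lemmas \ref{l3.2}, \ref{l3.3} and \ref{l3.4} together prove Theorem \ref{t3.1}.

\section{Residues and degrees}
An irreducible subvariety of $X$ is \emph{non-trivial} if $c$ does not vanish
identically on it.

\begin{theorem}\label{t4.1}
A non-trivial subvariety $Y$ of dimension $m\ge3$ satisfies
\[
(\deg Y)^{1/m}\ge C_1^{-1}m(k/m)^{1/32}.
\]
\end{theorem}

The proof uses \eqref{2.3} to compare linear forms on $Y$ with the residues of
$1/g$. The degree of the residue map on the full space of configurations of poles
was computed by Gendron and Tahar \cite{GT}, and by Chen and Prado \cite{CP} using
intersection theory. We need lower bounds on arbitrary subvarieties, and we prove
these directly from three elementary facts. In them, $v$ is a discrete valuation
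trivial on $\CC$, with valuation ring $\mathcal O$, and a bar denotes reduction.

\smallskip
(a) \emph{If a polynomial $G$ in characteristic zero has at least two distinct
roots, then $1/G$ has a non-zero residue.} Otherwise $1/G$ would have a rational
primitive with a zero of order $\deg G-1$ at infinity, but with at most $\deg G-2$
poles, counted with multiplicity.

\smallskip
(b) \emph{Let $A,B\in\mathcal O[U]$, where $B$ splits and $\bar B\ne0$. The sum of
the residues of $A/B$ at the roots reducing to $\alpha$ lies in $\mathcal O$, and
it reduces to the residue of $\bar A/\bar B$ at $\alpha$.} To see this, write
$B=B_1B_2$, where $B_1$ is monic and contains exactly these roots. Then $B_2$ is a
unit in $\mathcal O[U]/(B_1)$. The sum is the coefficient of $U^{\deg B_1-1}$ in the
remainder of $AB_2^{-1}$ modulo $B_1$, and this description commutes with reduction.

\smallskip
(c) \emph{Let $F$ be a function field of transcendence degree $s$, and let $v$ have
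value group $\ZZ$ and residue field $\bar F$. Suppose that $v(\phi_0)\ne0$, and that
$\phi_1,\ldots,\phi_{s-1}$ are units with algebraically independent reductions. Then}
\[
\infty>[F:\CC(\phi_0,\ldots,\phi_{s-1})]\ge
|v(\phi_0)|\,[\bar F:\CC(\bar\phi_1,\ldots,\bar\phi_{s-1})].
\]
Indeed, the $\phi_i$ are algebraically independent, and the field they generate has
value group $v(\phi_0)\ZZ$ and residue field $\CC(\bar\phi_1,\ldots,\bar\phi_{s-1})$.
The degree of an extension is at least the product of the ramification index and
the residue degree.

\smallskip
Give $\PP^{K-2}$ the coordinates $y_2,\ldots,y_K$, put $y_1=0$, and write
$G(U)=\prod_{j=1}^K(U-y_j)$. Let $Z\subseteq\PP^{K-2}$ be irreducible of dimension
$s$. Let $\nu(Z)$ be the number of indices $j$ for which $y_j$ vanishes on $Z$, so that
\begin{equation}\label{4.1}
1\le\nu(Z)\le K-s-1.
\end{equation}
Let $\cR(Z)$ be the complex span of the residues of $1/G$, taken over the function
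field of the cone on $Z$. Its elements are homogeneous of degree $1-K$, and it is
non-zero by (a). Define $\varrho(Z)$ to be the largest finite value of
\[
[\CC(Z):\CC(r_1/r_0,\ldots,r_s/r_0)]\qquad(r_0,\ldots,r_s\in\cR(Z)),
\]
or $0$ if there is none. Equivalently, $\varrho(Z)$ is the top self-intersection
number of the moving part of $\cR(Z)$ on a resolution of its base locus. For a point
one has $\varrho(Z)=1$.

We may treat the $y_j$ as functions on $Z$ by dividing by a non-zero coordinate.
Then, for each $v$ and each non-zero $y_l$, there is an $r\in\cR(Z)$ with
\begin{equation}\label{4.2}
v(r)=v(y_l)-\sum_{j=1}^K\min\{v(y_l),v(y_j)\}.
\end{equation}
For we can write $G(y_lU)=\gamma G_0(U)$, where $v(\gamma)$ is the sum in \eqref{4.2},
$G_0\in\mathcal O[U]$, and $\bar G_0$ is non-zero and vanishes at $0$ and $1$. By (a)
and (b), some sum of residues of $1/G_0$ is a unit. The residues of $1/G$ are those
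of $1/G_0$ multiplied by $y_l/\gamma$.

A \emph{section} of $Z$ will mean an irreducible component of $Z\cap\{y_l=0\}$, where
$y_l$ does not vanish identically on $Z$.

\begin{lemma}\label{l4.2}
If $Z'$ is a section of $Z$, then $\varrho(Z)\ge(\nu(Z')-1)\varrho(Z')$.
\end{lemma}

\begin{proof}
Divide by a coordinate not vanishing on $Z'$, and let $v$ be the valuation of a prime
divisor above $Z'$ on the normalisation of $Z$. Take $y_l$ of least positive
valuation. Then \eqref{4.2} gives $r\in\cR(Z)$ with $v(r)=-(\nu(Z')-1)v(y_l)$. By (b),
elements of $\cR(Z')$ realising $\varrho(Z')$ lift to elements $r_0,\ldots,r_{s-1}$
of $\cR(Z)$. Now apply (c) with $\phi_0=r/r_0$ and $\phi_i=r_i/r_0$.
\end{proof}

\begin{lemma}\label{l4.3}
Let $\dim Z=s$. For $1\le a\le s$, let $B_a<K$ be an integer such that
$\nu(Z')\le B_a$ for all irreducible $Z'\subseteq Z$ of codimension at most $a$. Then
\[
\varrho(Z)\ge(\nu(Z)-1)^s\prod_{a=1}^s\frac{K-B_a}{B_a}.
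\]
\end{lemma}

\begin{proof}
Write $\nu=\nu(Z)$, and let $j$ run over the $K-\nu$ indices with $y_j\ne0$. Take a
smooth projective model of $Z$ on which $(y_j)$, $(1/y_j)$ and $\cR(Z)$ all define
morphisms. The divisors
\[
H=-\min_j\dv y_j,\qquad\Psi=\max_j\dv y_j,\qquad L=-\min_{r\in\cR(Z)}\dv r
\]
are base-point free, and hence nef, while $\Sigma=\sum_j\dv y_j$ is principal. At each
prime divisor apply \eqref{4.2}, with $y_l$ of greatest finite valuation. This gives
$L\ge(\nu-1)\Psi+\Sigma$, and therefore $\varrho(Z)=L^s\ge(\nu-1)^s\Psi^s$.

Along a prime divisor whose image in $Z$ has codimension at most $a$, at least $K-B_a$
of the $y_j$ have the minimal valuation. Such a divisor has non-negative coefficient in
\[
(B_a-\nu)\Psi-(K-B_a)H-\Sigma.
\]
Every other prime divisor has zero intersection with $H^{s-a}$. Intersecting with
$\Psi^{a-1}H^{s-a}$, we deduce that
\[
B_a\Psi^aH^{s-a}\ge(K-B_a)\Psi^{a-1}H^{s-a+1}.
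\]
The lemma follows on combining these inequalities with $H^s\ge1$.
\end{proof}

\begin{lemma}\label{l4.4}
If $\dim Z=s\ge2$, then $\varrho(Z)\ge(s/C_2)^s(K/s)^{s/16}$.
\end{lemma}

\begin{proof}
Any chain of successive sections can be continued to a chain
$Z=Z_0\supset\ldots\supset Z_s$, and then $\nu(Z_a)\ge a+1$. Lemma \ref{l4.2} gives
$\varrho(Z)\ge s!$, so we may suppose that $\omega=K/s$ is at least $3$. Put
\[
t=\lceil s/4\rceil,\qquad u=\lfloor s/4\rfloor,\qquad B=\lfloor s\omega^{1/4}\rfloor,
\]
and note that $B\le K/2$. We shall use the inequality $a!\ge s^ae^{-s}$.

Suppose that some $Z'\subseteq Z$ of codimension at most $s-u$ has $\nu(Z')>B$. Take
successive sections containing $Z'$ until all the coordinates vanishing on $Z'$
vanish, and then continue arbitrarily. The resulting chain has $\nu(Z_{s-u})>B$. By
Lemma \ref{l4.2}, we have $\varrho(Z)\ge(s-u-1)!\,B^{u+1}$. This suffices, since
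$u+1\ge s/4$.

Otherwise, take any chain and apply Lemma \ref{l4.3} to $Z_t$. We may take $B_a=B$ for
$a\le s-t-u$, and by \eqref{4.1} we may take $B_a=K-(s-t-a)-1$ for the last $u$ values
of $a$. With Lemma \ref{l4.2}, this gives
\[
\varrho(Z)\ge t!\,\varrho(Z_t)\ge
t!\,t^{s-t}\bigl(\tfrac12\omega^{3/4}\bigr)^{s-t-u}\,u!\,K^{-u}.
\]
Here $u!K^{-u}\ge e^{-s}\omega^{-u}$. By considering $s$ modulo $4$, one checks that
$\frac34(s-t-u)-u\ge s/16$ for $s\ge2$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4.1}]
Let $D$ be a component of $Y\cap\{c=0\}$, so that $\dim D=m-1$. By Lemma \ref{l2.1},
we may relabel so that $\bz=(x_1,-x_1,\ldots,x_K,-x_K)$ on $D$, and so that $x_1^2$
has the greatest multiplicity among the functions $x_j^2$. As $D$ is a component of
a hyperplane section of $Y$, we have $\deg D\le\deg Y$. Put $y_j=x_j^2-x_1^2$, and
let $Z\subseteq\PP^{K-2}$ be the closure of the image of $D$. Its dimension $s$ is
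$m-1$ or $m-2$.

Divide by a coordinate $z_l$ not vanishing on $D$, and let $v$ be the valuation of a
prime divisor above $D$ on the normalisation of $Y$. The fraction on the right of
\eqref{2.3} reduces to
\[
\frac{2U\bar g'-\bar g}{\bar g^2}=\frac1{\bar g}-\Bigl(\frac{2U}{\bar g}\Bigr)',
\qquad\text{where}\quad\bar g(U)=G(U-x_1^2).
\]
It thus has the same residues as $1/G$. By (b) and \eqref{2.3},
\begin{equation}\label{4.3}
\text{each $r\in\cR(Z)$ is the reduction of $\ell(\bz)/c$ for some linear form $\ell$.}
\end{equation}
Choose $r_0,\ldots,r_s$ realising $\varrho(Z)$, with corresponding forms
$\ell_0,\ldots,\ell_s$. Apply (c) to $\phi_0=z_l/\ell_0$ and the ratios
$\ell_i/\ell_0$. When $s=m-2$, include also a ratio $z_{l'}/z_l$ whose reduction is
transcendental over $\CC(Z)$. In either case we obtain a linear projection of $Y$ to
$\PP^m$ of finite degree at least $\varrho(Z)$. Hence $\deg Y\ge\varrho(Z)$. When
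$s\ge2$ we have $s\ge\max\{m-2,m/2\}$, and the theorem follows from Lemma \ref{l4.4}.

There remains the case $m=3$, $s=1$. If $\nu(Z)\ge2$, let $B$ be the largest value of
$\nu$ at a point of $Z$. Lemmas \ref{l4.2} and \ref{l4.3} give $\varrho(Z)\ge B-1$ and
$\varrho(Z)\ge K/B-1$, so that $\deg Y\ge\sqrt K-1$.

If $\nu(Z)=1$, then the $y_j$ are distinct elements of the function field $F$ of the
cone on $Z$, and $x_1$ is transcendental over $F$. The polynomials $x_1^2+y_j$
$(2\le j\le K)$ are square-free and pairwise coprime. The function field of the cone
on $D$ therefore has degree $2^{K-1}$ over $F(x_1)$. But $F(x_1)$ contains three
algebraically independent quadratic forms, so B\'ezout's theorem bounds this degree by
$8\deg D$. Thus $\deg Y\ge2^{K-4}$. Both bounds are sufficient.
\end{proof}

\section{Curves and surfaces of small degree}
Call a non-trivial curve or surface \emph{special} if its degree is at most $k^{1/16}$.

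\begin{lemma}\label{l5.1}
Every special variety $Y$ satisfies $\#Y(P)\ll P^{2+\varepsilon}$.
\end{lemma}

\begin{proof}
For curves this is the trivial bound. An irreducible surface of degree $d\ge2$ in
$\PP^{n-1}$ has $O_{n,d,\varepsilon}(P^{2+\varepsilon})$ rational points of height at
most $P$. This is due to Heath-Brown \cite{HB} in $\PP^3$, and follows in general by
birational projection (see \cite{BHS}). It remains to show that no plane is
non-trivial.

Suppose that $Y$ is such a plane. By \eqref{2.2}, the restriction of $c$ to $Y$ is a
product of $2K-1$ linear forms. Let $D$ be any line on which it vanishes, and define
$x_j$ and $Z$ as in the proof of Theorem \ref{t4.1}. The argument for \eqref{4.3}
still applies. The forms $\ell$ occurring there vanish on $D$, so they are
proportional on $Y$. Hence $\dim\cR(Z)=1$. Since $\varrho(Z)\ge1$ by Lemma \ref{l4.2},
the variety $Z$ is a point.

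The binary quadratic forms $x_j^2$ on $D$ therefore lie on an affine line. This line
contains the squares of two independent linear forms $\xi$ and $\eta$, and so it
contains no other squares. Suppose that $\xi^2$ occurs $N$ times and $\eta^2$ occurs
$K-N$ times. Applying \eqref{2.2} with $z_i|_D=\xi$, and then with $z_i|_D=\eta$, we
see that the order of $c$ along $D$ is both $N$ and $K-N$. Thus every such line has
multiplicity $K/2$. It follows that $K/2$ is an integer dividing $2K-1$, which is
impossible for $K\ge3$.
\end{proof}

\begin{lemma}\label{l5.2}
When $k$ is large, all special varieties lie in one closed subset $\cE\subset X$ with
$\dim\cE\le k^{2/3}$.
\end{lemma}

\begin{proof}
Let $\cE$ be the closure of the union of the special curves. By taking hyperplane
sections, we see that it contains the special surfaces. The theory of Chow varieties
shows that the union of the special curves is constructible and defined over $\QQ$.
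It thus suffices to prove that each point of a special curve $\Gamma$ has
transcendence degree at most $k^{2/3}$ over $\QQ$.

Put $d=k^{1/16}$. There are at most $nd$ points of $\Gamma$ with $c=0$, and
Lemma \ref{l2.1} attaches a matching to each. A random set of indices of density
$2\sqrt{(\log n)/n}$ contains no pair of a given matching with probability at most
$n^{-2}$. So some set $R$ with $|R|\le4\sqrt{n\log n}$ contains a pair from each of
these matchings. The linear forms on $\Gamma$ make up a space of dimension between
$2$ and $d+1$. Since $\sum z_i=0$, this space is the affine span of the $z_i$. After
adding at most $d+2$ indices to $R$, we may suppose that it is the affine span of the
$z_i$ with $i\in R$. Projection to these coordinates then maps $\Gamma$ isomorphically
onto a curve $\Gamma_R$.

Only finitely many curves $\Gamma$ give rise in this way to the same $R$ and
$\Gamma_R$. Indeed, by \eqref{2.2}, each $u_{ij}$ is a linear form on $\Gamma_R$ whose
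zeros lie among those of $\prod_{a,b\in R,\,a<b}u_{ab}$. It has finitely many possible
divisors on the normalisation, and each divisor determines it up to a scalar. Hence,
for $j\notin R$ and each $i\in R$, the form $z_j$ lies on one of finitely many lines
through $-z_i$. As the points $-z_i$ are not collinear, two of these lines are
distinct. This leaves finitely many possibilities for $z_j$.

Choose $a,b\in R$ with $z_a/z_b$ non-constant. For every other $i\in R$, choose a
non-zero form of degree at most $d$ in $z_a,z_b,z_i$ that vanishes on $\Gamma$. Let
$F$ be the field generated by all their coefficients. In the coordinates indexed by
$R$, only finitely many irreducible curves with $z_a/z_b$ non-constant satisfy these
equations. By the previous paragraph, $\Gamma$ has finitely many conjugates under
$\mathrm{Aut}(\CC/F)$, and so it is defined over $\overline F$. Each of its points
therefore has transcendence degree at most $|R|(d+2)^2+1\le k^{2/3}$.
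\end{proof}

\section{An iterated determinant method}
We use Heath-Brown's $p$-adic form \cite{HB} of the determinant method of Bombieri and
Pila \cite{BP}. A single modulus has to lower the dimension many times, although the
auxiliary varieties may have bad reduction at its prime factors. We overcome this by
comparing moduli that differ by one prime, an idea drawn from Salberger's work
\cite{Sal}.

\begin{lemma}\label{l6.1}
Fix $\theta>0$, and let $Y\subset\PP^{n-1}$ be irreducible of dimension $m$ and degree
$O(1)$. Then $Y(P)$ is covered by $O_\theta(P^{m\theta+\varepsilon})$ irreducible
subvarieties $Z\subseteq Y$ with $\deg Z\le(50/\theta)^{\dim Z}$.
\end{lemma}

\begin{proof}
Let $\cP$ be a set of $\lceil\log P\rceil$ primes between $P^{\theta/(8n)}$ and
$2P^{\theta/(8n)}$. For $A\subseteq\cP$ with $|A|\le8n$, divide $Y(P)$ into classes $S$
according to the reductions modulo the primes in $A$. Any $m+2$ coordinates satisfy a
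non-zero homogeneous relation of degree $O(1)$ on $Y$, and hence one with coprime
integer coefficients on $Y(P)$. Modulo $p$, these relations define a variety of
dimension at most $m$ and degree $O(1)$, which has $O(p^m)$ points. So there are
$O(P^{m\theta+\varepsilon})$ pairs $(A,S)$.

For each pair we construct a family $\mathcal F(A,S)$ of irreducible subvarieties of
$Y$, by induction on $|A|$. Begin with $Y$ and the members of all $\mathcal F(A',S')$
with $A'\subsetneq A$ and $S'\supseteq S$. Then close the family under the following
operations.
\begin{enumerate}
\item Add the components of the intersection of two members.
\item Add the components of the singular locus of a member.
\item Given a member $Z$, put $D=20(\deg Z+n)$. If some form of degree $D$ vanishes
on $S\cap Z$ but not on $Z$, choose one such form, once and for all, and add the
components of its zero set on $Z$.
\end{enumerate}
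Each new variety has smaller dimension than those that produced it. By B\'ezout's
theorem, the family has $O(1)$ members, each of degree $O(1)$. It therefore suffices
to show that each $\bx\in Y(P)$ lies on a member of some family that satisfies the
stated bound on the degree.

Fix $\bx$, represented by a primitive integer vector. For each $A$, let $S$ be the
class of $\bx$. By (1), there is a unique smallest member $Z=Z(A)$ of $\mathcal F(A,S)$
containing $\bx$, and it decreases as $A$ increases. By (2), the point $\bx$ is
non-singular on $Z$. By (3), the forms of degree $D$ vanishing on $Z$ are exactly those
vanishing on $S\cap Z$. They thus have a basis with integer coefficients of size
$P^{O(1)}$. Since $D\ge\deg Z$, their gradients at $\bx$ span a space of dimension
$n-1-\dim Z$, as one sees by taking cones over $Z$. Call $p$ \emph{good} for $Z$ if
there are $n-1-\dim Z$ integral forms vanishing on $Z$ whose gradients at $\bx$ are
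independent modulo $p$. The other primes divide a non-zero integer of size $P^{O(1)}$,
so only $O(1)$ of them lie in $\cP$.

Choose a random sequence $p_1,\ldots,p_{8n}$ of distinct primes in $\cP$, and put
$Z_i=Z(\{p_1,\ldots,p_i\})$. This chain has fewer than $n$ strict inclusions. Hence
$\Pr(Z_i\ne Z_{i-1})\le1/4$ for some $i$ with $4n<i\le8n$. The prime $p_i$ is good for
$Z_{i-1}$ with probability $1-O(1/\log P)$, and so it is good for $Z_i$ with
probability at least $1/2$. By symmetry, the same holds for each of $p_1,\ldots,p_i$.
Thus some $A$ contains at least $2n$ primes good for $Z=Z(A)$. Their product $q$ is at
least $P^{\theta/4}$.

Write $e=\dim Z$ and $d=\deg Z$. We may suppose that $e\ge1$. Let $h$ be the dimension
of the space of forms of degree $D$ on $Z$. Birational projection onto a hypersurface
shows that
\[
h\ge\binom{D+e+1}{e+1}-\binom{D-d+e+1}{e+1}\ge\frac{d(D-d)^e}{e!}.
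\]
By (3), there are $h$ monomials of degree $D$ and $h$ points of $S\cap Z$ whose matrix
of values has non-zero determinant $\Delta$. Plainly $|\Delta|\le h!P^{Dh}$.

Let $p\mid q$. After each point is scaled by a $p$-adic unit, the implicit function
theorem expresses these monomials as power series over $\ZZ_p$ in $e$ parameters, which
take values in $p\ZZ_p$ at our points. Put $b=\lfloor d^{1/e}D/4\rfloor$. The number of
monomials of degree less than $b$ in the parameters is at most $(b+e)^e/e!\le h/2$.
After a unimodular change of basis over $\ZZ_p$, at least $h/2$ of the series have no
terms of degree less than $b$. Hence $v_p(\Delta)\ge bh/2$. We conclude that
$q^{bh/2}\le h!P^{Dh}$. Since $b\ge d^{1/e}D/5$ and $P$ is large, this gives
$d^{1/e}\le50/\theta$.
\end{proof}

\begin{lemma}\label{l6.2}
Let $m\ge1$, and let $Y\subseteq X$ be irreducible of degree $O(1)$ and dimension at
most $m$. Then the points of $Y(P)$ with $c\ne0$ are covered by
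$O(P^{C_3(m/k)^{1/32}})$ varieties, each of which is a point or is special.
\end{lemma}

\begin{proof}
We may suppose that $C_1\ge2$. Put $\gamma(x)=C_1^{-1}x(k/x)^{1/32}$, an increasing
function of $x$. Every non-trivial variety of dimension $e\ge1$ that is not special has
degree at least $\gamma(e)^e$. This is Theorem \ref{t4.1} for $e\ge3$, and it follows
from the definition of a special variety for $e\le2$.

Apply Lemma \ref{l6.1} with $\theta=51/\gamma(m/2)$. Each resulting non-trivial variety
is special or has dimension less than $m/2$, and $m\theta\le102\,C_1(m/k)^{1/32}$.
Repeat the argument on those that are not special, with $m$ replaced by
$m/2,m/4,\ldots$, until only points remain. The exponents are bounded by the terms of
a convergent geometric series, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.1}]
By enlarging $C$, we may suppose that $k$ is large. Let $N(P)$ be the number of points
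of $X(P)$ with $c\ne0$. Applying Lemma \ref{l6.2} to the components of $\cE$, and then
Lemma \ref{l5.1}, we find that the points on $\cE$ contribute
$O(P^{2+C_3k^{-1/96}+\varepsilon})$ to $N(P)$.

For the other points, intersect the varieties of Theorem \ref{t3.1} with $X$, and apply
Lemma \ref{l6.2} to each component, with $m=14\delta n$. The special varieties that
arise lie in $\cE$ and may be discarded. Hence the points outside $\cE$ contribute
$O(P^{2+33\delta+C_4\delta^{1/32}})$. Since $\delta\le2k^{-1/31}$, we obtain
$N(P)\ll P^{\lambda_k}$ for a suitable absolute constant $C$. Finally, sorting the
solutions by the greatest common divisor $t$ of their coordinates gives
\[
V_k(P)-L_k(P)=2\sum_{1\le t\le P}N(P/t)\ll P^{\lambda_k}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.2}]
The vector $(x_1^d,\ldots,x_{k+1}^d,-y_1^d,\ldots,-y_{k+1}^d)$ solves \eqref{1.1}, and it
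is trivial only when $\mathbf y$ is a permutation of $\bx$. Thus
$V_{k,d}^*(P)-L_k^*(P)\le V_k(P^d)-L_k(P^d)$, and Theorem \ref{t1.1} applies.
\end{proof}

\section{Obstacles to further improvement}
Two obstacles separate Theorem \ref{t1.1} from the exponent $1$. First, a matching
imposes $n/2$ linear conditions on $n$ variables. This accounts for the factor
$\frac12$ in Lemma \ref{l2.3}, and so for the modulus of size $P^2$ in
Lemma \ref{l3.2}.

Second, a single non-trivial line defined over $\QQ$ would supply $\gg P^2$ solutions,
and we have not excluded such lines. Over the reals they exist for every $k$, as is
shown by
\[
z_j=x\cos\frac{2\pi j}{2k+1}+y\sin\frac{2\pi j}{2k+1}\quad(1\le j\le2k+1),
\qquad z_{2k+2}=0.
\]
A proof of an exponent below $2$ would therefore have to take account of the fields of
definition of the special varieties.

\end{document}
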